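\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\Dens}{\mathrm{Dens}}
\newcommand{\Meas}{\mathrm{Meas}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inprod}[2]{\left\langle #1, #2 \right\rangle}

\title{Joint Quantum Elicitation and\\ Near-Optimal Shadow Tomography}
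\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  A classical principal can score any number of forecasts against the same sample, and $O(\eps^{-2}\log m)$ samples determine the expected scores of $m$ forecasts to within $\eps$.
  For a quantum state, each forecast may call for a different measurement, and evaluating all of them is Aaronson's shadow tomography problem.
  The best known bounds exceed the classical rate by a factor of $\min\{\log m,\sqrt{\log d}/\eps\}$, where $d$ is the dimension.
  This paper shows that
  \[
    O\!\left(\frac{\log m}{\eps^2}\,\log^2\frac{\log d}{\eps}\right)
  \]
  copies suffice.
  When the number of qubits and $1/\eps$ are polynomial in $\log m$, this bound is optimal up to a factor of $O((\log\log m)^2)$.
  It follows from a structural result: for every prior on states, there is an estimator whose error is the sum of a matrix which is subgaussian in every direction and a matrix which is small in trace norm.
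  Consequences include a chaining bound for infinite classes of observables, and truthful wagering mechanisms and prediction markets which are settled accurately from few copies.
\end{abstract}

\section{Introduction}

Many mechanisms in information elicitation compare several reports against the same evidence.
A wagering mechanism pays each agent according to how their score compares with the others'.
A prediction market pays each trader for improving on the previous one.
A learning algorithm selects the hypothesis with the best score on the data.
All three rely on the fact that classical evidence can be reused: by a union bound, $O(\eps^{-2}\log m)$ samples reveal the expected scores of $m$ reports to within $\eps$.

Quantum evidence is consumed when it is measured.
In the quantum scoring rules of Frongillo~\cite{frongillo}, the report determines which measurement is applied to the unknown state $\rho$.
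As he points out when discussing wagering mechanisms and prediction markets, different agents may then call for different measurements, while the principal can perform only one.
How many copies of $\rho$ does the principal need in order to evaluate everyone?

Since expected scores are linear in $\rho$, the task is to estimate $\inprod{A_1}{\rho},\ldots,\inprod{A_m}{\rho}$ for given observables $A_i$.
This is \emph{shadow tomography}~\cite{aaronson}, and its copy complexity is a central open problem in quantum learning.
No lower bound is known beyond the classical $\eps^{-2}\log m$.
The known upper bounds exceed it by a factor which is polynomial either in $\log m$ or in the number of qubits and $1/\eps$ (Table~\ref{tab:bounds}).

\begin{table}[t]
  \centering
  \begin{tabular}{ll}
    \toprule
    Source & Copies, divided by $\eps^{-2}\log m$\\
    \midrule
    Aaronson~\cite{aaronson} & $\tilde O(\log^3 m\cdot\log d/\eps^2)$\\
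    B\u adescu and O'Donnell~\cite{bo} & $\tilde O(\log m\cdot\log d/\eps^2)$\\
    Chen, O'Donnell, Pelecanos, and Wright~\cite{copw} & $O(\sqrt{\log d}/\eps)$\\
    Jeronimo, Huang, and Liu~\cite{jhl}; Grewal et al.~\cite{gpstw} & $O(\log m)$\\
    This paper & $O\bigl(\log^2(\sqrt{\log d}/\eps)\bigr)$\\
    \midrule
    Lower bound, for $\log m\leq d^2$~\cite{aaronson} & $\Omega(1)$\\
    \bottomrule
  \end{tabular}
  \caption{Shadow tomography of $m$ observables in dimension $d$, with accuracy $\eps$ and constant failure probability.}
  \label{tab:bounds}
\end{table}

This paper reduces the gap to $O((\log\log d+\log(1/\eps))^2)$ (\S~\ref{sec:joint}).
For example, the acceptance probabilities of all circuits with $g\geq q$ gates on an unknown $q$-qubit state can be learned from $\tilde O(g/\eps^2)$ copies.
The earlier bounds in Table~\ref{tab:bounds} give $\tilde O(\min\{g^2/\eps^2,\,g\sqrt q/\eps^3\})$.

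The proof fixes a prior on states, and uses a measurement whose outcome is another state from the prior, so that measuring is one step of a reversible Markov chain (\S~\ref{sec:reversible}).
The chain can be used in two ways.
We can perform the measurement, and learn about the quantity to be estimated.
Or we can leave the copies alone, and replace that quantity by its average over one step of the chain.
We show that averaging introduces only a subgaussian error, and that a random choice between the two operations halves, in expectation, the Holevo information of what remains to be learned.
This information starts at no more than $\log d$, so few rounds are needed (\S~\ref{sec:estimation}).
We then apply the result to multi-agent mechanisms and to learning (\S~\ref{sec:applications}).
We do not obtain the exact classical rate, and our measurements are not computationally efficient; \S~\ref{sec:discussion} discusses these and other open questions.

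\subsection{Prior work}

The first three bounds in Table~\ref{tab:bounds} maintain a hypothesis state and correct it one observable at a time.
An entropy argument limits the number of corrections to $O(\log d/\eps^2)$~\cite{achkn}.
We also measure progress by entropy, but each of our rounds removes a constant fraction of it.
The classical rate is known to be achievable when $\eps=O(1/d)$~\cite{psw}.

Closest to this paper are the independent works of Jeronimo, Huang, and Liu~\cite{jhl} and Grewal, Pelecanos, Spilecki, Tang, and Wright~\cite{gpstw}, which prove the dimension-free bound $O(\eps^{-2}\log^2 m)$.
Our bound is smaller when $\log d$ and $1/\eps$ are $\exp(o(\sqrt{\log m}))$, and theirs remains better for much larger $d$.
From both we take the reduction to a known prior by the minimax theorem, which Harrow and Winter~\cite{hw} used for state discrimination.
From~\cite{jhl} we also take the idea of measuring batches of copies under successive posteriors, and the use of recoverability~\cite{jrsww} to bound the bias of a measurement.
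The new ingredients are a bias bound in terms of the relative entropy which the measurement \emph{loses} (Proposition~\ref{prop:bias}), the resulting subgaussian bound for averaging (Proposition~\ref{prop:smoothing}), and the procedure which interleaves averaging with measurement.

Grewal et al.\ observe that the error of the pretty good measurement can have polynomial tails, which obstructs a union bound.
They conjecture that $O(\eps^{-2}\log m)$ copies nonetheless suffice under any known prior, with a measurement that does not depend on the observables.
Theorem~\ref{thm:prior} proves this up to the factor above.
It allows for heavy tails, but confines them to a term which is small in trace norm and so needs no union bound.

\section{Background}

\subsection{Quantum states, measurement, and entropy}

We follow the notation of~\cite{frongillo,watrous}, except that $d$ is the dimension and $n$ the number of copies.
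Let $\X=\C^d$ with $d\geq 2$.
Write $\Herm(\X)$ for the Hermitian operators on $\X$, with $\inprod{A}{B}=\Tr(AB)$, and $\Dens(\X)$ for the density matrices.
The operator and trace norms are $\|\cdot\|$ and $\|\cdot\|_1$.
Logarithms are natural unless marked otherwise, and $\Delta_\Theta$ is the set of distributions on a finite set $\Theta$.

A \emph{measurement} $\mu\in\Meas_\Y(\X)$ is a finite family $\{\mu_y\}_{y\in\Y}$ of positive semidefinite operators summing to $I$.
On the state $\rho$, it returns $y$ with probability $\inprod{\mu_y}{\rho}$.
An \emph{$n$-copy estimator} is a measurement on $\X^{\otimes n}$ whose outcomes $\hat\rho$ lie in $\Dens(\X)$; it is applied to $\rho^{\otimes n}$.
Any finite adaptive sequence of coin flips and measurements on $n$ copies, ending with the output of a state, defines such an estimator.

Von Neumann entropy is $H(\rho)=-\inprod{\log\rho}{\rho}\in[0,\log d]$, and relative entropy is $D(\rho\|\sigma)=\inprod{\log\rho-\log\sigma}{\rho}$.
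We use the same symbols for classical distributions.
Relative entropy is jointly convex and does not increase under quantum channels, which include state preparation and measurement.
It satisfies Pinsker's inequality, $\|\rho-\sigma\|_1^2\leq 2D(\rho\|\sigma)$.
See~\cite[Ch.~5]{watrous} for these facts.

Given $\pi\in\Delta_\Theta$ and a family of states $\omega=(\omega_x)_{x\in\Theta}$, write $\omega(\pi)=\sum_x\pi_x\omega_x$.
The \emph{Holevo information} is
\begin{equation}
  \label{eq:holevo}
  \chi(\pi,\omega)=H(\omega(\pi))-\sum_x\pi_xH(\omega_x)=\sum_x\pi_xD\bigl(\omega_x\,\|\,\omega(\pi)\bigr)\in[0,\log d]~.
\end{equation}

\subsection{Quantum scores}

Let $\R$ be a set of reports.
A \emph{quantum score} $S=(s,\mu)$ assigns to each $r\in\R$ a measurement $\mu(r)$ on $\X$ and a payment $s(r,y)$ for each of its outcomes~\cite{frongillo}.
The expected score is
\[
  S(r;\rho)=\inprod{Z_S(r)}{\rho},\qquad Z_S(r)=\sum_y s(r,y)\mu(r)_y~.
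\]
When $\R=\Dens(\X)$, the score is \emph{(strictly) truthful} if $r=\rho$ (uniquely) maximizes $S(r;\rho)$ for every $\rho$.
We call $S$ \emph{bounded} if $|s|\leq 1$, in which case $\|Z_S(r)\|\leq 1$.
Every Hermitian $A$ with $\|A\|\leq 1$ arises in this way, by measuring in an eigenbasis of $A$ and paying the eigenvalue.

\subsection{Trace inequalities}

The Gibbs variational principle states that for every Hermitian $K$ and every state $\tau$ on the same space,
\begin{equation}
  \label{eq:gibbs}
  \inprod{K}{\tau}+H(\tau)\leq\log\Tr e^K~.
\end{equation}
In its classical form, for $\pi\in\Delta_\Theta$ of full support and $g:\Theta\to\reals$,
\begin{equation}
  \label{eq:gibbs-classical}
  \log\sum_x\pi_xe^{g(x)}=\max_{\nu\in\Delta_\Theta}\Bigl\{\sum_x\nu_xg(x)-D(\nu\|\pi)\Bigr\}~.
\end{equation}
Hoeffding's lemma, applied to the outcome of measuring $A\in\Herm(\X)$ in the state $\tau$, gives
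\begin{equation}
  \label{eq:hoeffding}
  \log\inprod{e^A}{\tau}\leq\inprod{A}{\tau}+\tfrac12\|A\|^2~.
\end{equation}
Finally, we need Lieb's three-matrix inequality.

\begin{theorem}[{\cite[Theorem 7]{lieb}}]
  \label{thm:lieb}
  For positive definite matrices $B,C,E$ of the same size,
  \[
    \Tr\exp(\log B-\log C+\log E)\leq\int_0^\infty\Tr\bigl[B\,(C+uI)^{-1}E\,(C+uI)^{-1}\bigr]\,du~.
  \]
\end{theorem}

\section{Joint Scores}
\label{sec:joint}

The principal announces a bounded quantum score $S$, collects reports $r_1,\ldots,r_m$, and then measures $n$ copies of the state.

\begin{definition}
  A \emph{joint score} on $n$ copies assigns to each profile $(r_1,\ldots,r_m)\in\R^m$ a measurement on $\X^{\otimes n}$ whose outcomes are vectors $\hat s\in\reals^m$.
  It \emph{implements} $S$ if $\E\hat s_i=S(r_i;\rho)$ for all profiles, all $i$, and all $\rho$.
  It is \emph{$(\eps,\delta)$-accurate} for $S$ if, for all profiles and all $\rho$,
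  \[
    \Pr\Bigl[\max_i|\hat s_i-S(r_i;\rho)|>\eps\Bigr]\leq\delta~.
  \]
\end{definition}

Implementation preserves the incentives of $S$.
Accuracy ensures that the realized scores reflect the quality of the reports, as is needed to rank the agents or to choose among hypotheses.
Achieving accuracy for every bounded score is precisely the shadow tomography problem.

\subsection{Motivating examples}

\begin{example}[Fixed measurements]
  If $\mu(r)$ does not depend on $r$, measure each copy and set $\hat s_i=\frac1n\sum_{k=1}^ns(r_i,y_k)$.
  This joint score implements $S$ with values in $[-1,1]$.
  By Hoeffding's inequality, it is $(\eps,\delta)$-accurate once $n\geq 2\eps^{-2}\log(2m/\delta)$.
\end{example}

Every finite quantum score is equivalent to one with a fixed measurement~\cite{frongillo}, so this example may appear to settle the matter.
The equivalent score can have much larger payments, however.
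The following standard use of anticommuting observables shows that this is unavoidable.

\begin{example}[Anticommuting observables]
  \label{ex:anticommuting}
  Let $m\geq2$, and let $A_1,\ldots,A_m$ be Hermitian with $A_i^2=I$ and $A_iA_j=-A_jA_i$ for $i\neq j$.
  Then $\Tr A_i=0$ and $\|\sum_iv_iA_i\|=\|v\|_2$ for $v\in\reals^m$.
  Suppose $Z_S(r_i)=A_i$, and that a measurement $\{\mu_v\}$ on $n$ copies, with outcomes $v\in[-b,b]^m$, implements $S$ at this profile.
  Taking $\rho=(I+aA_i)/d$ gives $\sum_vv_i\inprod{\mu_v}{\rho^{\otimes n}}=a$.
  Differentiate at $a=0$ and sum over $i$.
  With $A_i^{(k)}$ denoting $A_i$ acting on the $k$th copy,
  \[
    m=\sum_{k=1}^n\sum_vd^{-n}\Bigl\langle\mu_v,\sum_iv_iA_i^{(k)}\Bigr\rangle\leq n\max_v\|v\|_2\leq nb\sqrt m~.
  \]
  Hence $b\geq\sqrt m/n$.
\end{example}

\subsection{Main result}

Despite this obstacle, accuracy costs little more than it does classically.
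Define
\[
  T(d,\eps)=\left\lceil\log_2\frac{32\log d}{\eps^2}\right\rceil~.
\]

\begin{theorem}
  \label{thm:main}
  Let $A_1,\ldots,A_m\in\Herm(\C^d)$ satisfy $\|A_i\|\leq1$, let $\eps\in(0,1]$, and let $T=T(d,\eps)$.
  There is an estimator $\hat\rho$ on
  \[
    n=T\left\lceil\frac{32\,T\log(2m)}{\eps^2}\right\rceil
  \]
  copies such that, for every $\rho\in\Dens(\C^d)$,
  \[
    \E\max_{i}\bigl|\inprod{A_i}{\hat\rho}-\inprod{A_i}{\rho}\bigr|\leq\eps~.
  \]
\end{theorem}

We prove the theorem in \S~\ref{sec:reversible} and \S~\ref{sec:estimation}.
The usual high-probability form follows by taking medians.

\begin{corollary}
  \label{cor:shadow}
  For $\delta\in(0,1)$, one can use $O\bigl(\eps^{-2}\,T(d,\eps)^2\log(2m)\log(2/\delta)\bigr)$ copies of $\rho$ to produce $e_1,\ldots,e_m\in[-1,1]$ such that $\max_i|e_i-\inprod{A_i}{\rho}|\leq\eps$ with probability at least $1-\delta$.
\end{corollary}
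\begin{proof}
  Apply Theorem~\ref{thm:main} with $\eps/4$, independently $k=\lceil8\log(1/\delta)\rceil$ times.
  By Markov's inequality, each run has maximum error at most $\eps$ with probability at least $3/4$.
  By Hoeffding's inequality, more than half of the runs do, except with probability $e^{-k/8}\leq\delta$.
  Let $e_i$ be a median of the $k$ values $\inprod{A_i}{\hat\rho}$.
\end{proof}

For constant $\delta$, small $\eps$, and large $m$ and $d$, Aaronson~\cite{aaronson} shows that $\Omega(\eps^{-2}\min\{\log m,d^2\})$ copies are necessary.
Full tomography uses $O(\eps^{-2}d^2)$ copies~\cite{ow}.
Corollary~\ref{cor:shadow} therefore determines the copy complexity of shadow tomography up to a factor of $O(T(d,\eps)^2)$.

\section{Reversible Measurements}
\label{sec:reversible}

Suppose for now that the principal has a prior.
An \emph{ensemble} consists of a finite set $\Theta$, a family $\rho=(\rho_x)_{x\in\Theta}$ of positive definite states, and a distribution $\pi\in\Delta_\Theta$ of full support.
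A label $X$ is drawn from $\pi$, and the principal receives copies of $\rho_X$.

\subsection{Definition}

For $t\geq0$, let $\sigma_t=\sum_x\pi_x\rho_x^{\otimes t}$, where the zeroth tensor power is the scalar $1$.
For $y\in\Theta$, define
\[
  \mu^t_y=\pi_y\int_0^\infty(\sigma_t+uI)^{-1}\rho_y^{\otimes t}\,(\sigma_t+uI)^{-1}\,du~.
\]
These operators are positive definite and sum to $\int_0^\infty\sigma_t(\sigma_t+uI)^{-2}du=I$, so they form a measurement on $t$ copies.
It is the variant of the pretty good measurement studied by Beigi and Tomamichel~\cite{bt}.
Let
\[
  P_t(x,y)=\inprod{\mu_y^t}{\rho_x^{\otimes t}}>0
\]
be the probability of outcome $y$ given $X=x$.
By cyclicity of the trace, $\pi_xP_t(x,y)=\pi_yP_t(y,x)$.
In particular $\pi P_t=\pi$, where distributions are viewed as row vectors.

\begin{definition}
  Fix a batch size $N\geq1$, and let $w_t=(2t+1)/N^2$ for $0\leq t<N$; these weights sum to one.
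  The \emph{reversible measurement} for $\pi$ is the measurement on $\X^{\otimes N}$ with operators $\sum_{t=0}^{N-1}w_t\,\mu^t_y\otimes I$, for $y\in\Theta$.
  Its \emph{kernel} is $P=\sum_{t=0}^{N-1}w_tP_t$.
\end{definition}

That is, we draw $t$ with probability $w_t$, apply $\mu^t$ to the first $t$ copies, and forget $t$.
Since $\pi_xP(x,y)=\pi_yP(y,x)$, the outcome $Y$ satisfies
\begin{equation}
  \label{eq:posterior}
  \Pr[Y=y]=\pi_y,\qquad\Pr[X=x\mid Y=y]=P(y,x)~.
\end{equation}

\subsection{Bias}

Suppose that $X$ is actually drawn from some $\nu\in\Delta_\Theta$, while the measurement is still the one designed for $\pi$.
The mean of the true state is then $\rho(\nu)=\sum_x\nu_x\rho_x$, and the mean of $\rho_Y$ is $\rho(\nu P)$.
We wish to bound the difference.
Set
\[
  \tau_t=\sum_x\nu_x\rho_x^{\otimes t},\qquad D_t=D(\tau_t\|\sigma_t)~.
\]

The first step says that $\mu^t$ can be biased only if one more copy would help to distinguish $\nu$ from $\pi$.
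This is a recoverability inequality of the kind used in~\cite{jhl}.
We give a direct proof, following the proof of strong subadditivity by Lieb and Ruskai~\cite{lr} and its refinement by Sutter, Berta, and Tomamichel~\cite{sbt}.

\begin{lemma}
  \label{lem:one-copy}
  For all $\nu\in\Delta_\Theta$, $t\geq0$, and $A\in\Herm(\X)$,
  \[
    \inprod{A}{\rho(\nu)-\rho(\nu P_t)}\leq D_{t+1}-D_t+\tfrac12\|A\|^2~.
  \]
\end{lemma}
\begin{proof}
  On $\X^{\otimes t}\otimes\X$, let
  \[
    K=\log\sigma_{t+1}-\log(\sigma_t\otimes I)+\log(\tau_t\otimes e^A)~.
  \]
  The marginals of $\tau_{t+1}$ on the two factors are $\tau_t$ and $\rho(\nu)$.
  As $\log(\tau_t\otimes e^A)=\log\tau_t\otimes I+I\otimes A$, eq.~\eqref{eq:gibbs} gives
  \begin{equation}
    \label{eq:one-copy}
    \inprod{A}{\rho(\nu)}+D_t-D_{t+1}=\inprod{K}{\tau_{t+1}}+H(\tau_{t+1})\leq\log\Tr e^K~.
  \end{equation}
  Now apply Theorem~\ref{thm:lieb}, and expand $\sigma_{t+1}=\sum_y\pi_y\,\rho_y^{\otimes t}\otimes\rho_y$:
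  \begin{align*}
    \Tr e^K
    &\leq\int_0^\infty\Tr\Bigl[\sigma_{t+1}\Bigl((\sigma_t+uI)^{-1}\tau_t\,(\sigma_t+uI)^{-1}\otimes e^A\Bigr)\Bigr]du\\
    &=\sum_y\inprod{\mu^t_y}{\tau_t}\inprod{e^A}{\rho_y}
    =\inprod{e^A}{\rho(\nu P_t)}~.
  \end{align*}
  The last equality uses $\inprod{\mu_y^t}{\tau_t}=(\nu P_t)_y$.
  By eq.~\eqref{eq:hoeffding}, we obtain $\log\Tr e^K\leq\inprod{A}{\rho(\nu P_t)}+\frac12\|A\|^2$.
  Combining with eq.~\eqref{eq:one-copy} gives the result.
\end{proof}

Averaging Lemma~\ref{lem:one-copy} uniformly over $t$ would bound the bias in terms of $D(\nu\|\pi)$.
We will apply many kernels in succession, and want to pay for $D(\nu\|\pi)$ only once.
The increasing weights $w_t$ are chosen so that each kernel is charged only for the relative entropy it removes.

\begin{proposition}
  \label{prop:bias}
  For all $\nu\in\Delta_\Theta$ and $A\in\Herm(\X)$,
  \[
    \inprod{A}{\rho(\nu)-\rho(\nu P)}\leq D(\nu\|\pi)-D(\nu P\|\pi)+\frac{2\|A\|^2}{N}~.
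  \]
\end{proposition}
\begin{proof}
  Let $c_t=w_0+\cdots+w_t=(t+1)^2/N^2$.
  Apply Lemma~\ref{lem:one-copy} to the matrix $(w_t/c_t)A$, multiply by $c_t$, and sum over $t$:
  \[
    \inprod{A}{\rho(\nu)-\rho(\nu P)}\leq\sum_{t=0}^{N-1}c_t(D_{t+1}-D_t)+\frac{\|A\|^2}{2}\sum_{t=0}^{N-1}\frac{w_t^2}{c_t}~.
  \]
  We have $w_t^2/c_t=(2t+1)^2/(N^2(t+1)^2)\leq4/N^2$, so the last term is at most $2\|A\|^2/N$.
  Exchanging the order of summation,
  \[
    \sum_{t=0}^{N-1}c_t(D_{t+1}-D_t)=D_N-\sum_{t=0}^{N-1}w_tD_t~.
  \]
  The channel which prepares $\rho_x^{\otimes N}$ from $x$ sends $(\nu,\pi)$ to $(\tau_N,\sigma_N)$, so $D_N\leq D(\nu\|\pi)$.
  The measurement $\mu^t$ sends $(\tau_t,\sigma_t)$ to $(\nu P_t,\pi)$, so $D_t\geq D(\nu P_t\|\pi)$.
  By convexity, $\sum_tw_tD_t\geq D(\nu P\|\pi)$.
\end{proof}

\subsection{Smoothing}

Our estimator will replace $\rho_X$ by a surrogate which is easier to learn.
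A \emph{target} is any family of states $\omega=(\omega_x)_{x\in\Theta}$ on $\X$.
To \emph{smooth} a target is to replace it by $P\omega$, where
\[
  (P\omega)_x=\sum_yP(x,y)\,\omega_y~.
\]
The kernel $P$ is always built from the physical states $\rho_x$, whatever the target.

We track two quantities.
The Holevo information $\chi(\pi,\omega)$ measures how much remains to be learned about $\omega_X$.
The distance from $\omega_X$ to $\rho_X$ is measured by the moment generating function
\[
  M_A(\pi,\omega)=\sum_x\pi_x\exp\inprod{A}{\rho_x-\omega_x},\qquad A\in\Herm(\X)~.
\]
Smoothing increases this function no more than adding independent Gaussian noise of variance $4\|A\|^2/N$ to the exponent would.

\begin{proposition}
  \label{prop:smoothing}
  For every target $\omega$ and every $A\in\Herm(\X)$,
  \[
    M_A(\pi,P\omega)\leq e^{2\|A\|^2/N}M_A(\pi,\omega)~.
  \]
\end{proposition}
\begin{proof}
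  Let $\nu\in\Delta_\Theta$.
  As $\sum_x\nu_x(P\omega)_x=\omega(\nu P)$, we have
  \[
    \sum_x\nu_x\inprod{A}{\rho_x-(P\omega)_x}
    =\inprod{A}{\rho(\nu)-\rho(\nu P)}+\sum_y(\nu P)_y\inprod{A}{\rho_y-\omega_y}~.
  \]
  Bound the first term by Proposition~\ref{prop:bias}.
  By eq.~\eqref{eq:gibbs-classical}, the second is at most $D(\nu P\|\pi)+\log M_A(\pi,\omega)$.
  The terms $D(\nu P\|\pi)$ cancel, leaving
  \[
    \sum_x\nu_x\inprod{A}{\rho_x-(P\omega)_x}-D(\nu\|\pi)\leq\frac{2\|A\|^2}{N}+\log M_A(\pi,\omega)~.
  \]
  By eq.~\eqref{eq:gibbs-classical} again, the maximum of the left side over $\nu$ is $\log M_A(\pi,P\omega)$.
\end{proof}

This passage from an entropy inequality to an exponential moment is the duality of Bobkov and G\"otze~\cite{bg}.

We turn to the Holevo information.
By eq.~\eqref{eq:posterior}, the smoothed target $(P\omega)_y$ is also the posterior mean of $\omega_X$ given the outcome $y$.
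As a result, the information left after measuring and the information left after smoothing add up to the original amount.

\begin{lemma}
  \label{lem:split}
  For every target $\omega$,
  \[
    \sum_y\pi_y\,\chi\bigl(P(y,\cdot),\omega\bigr)+\chi(\pi,P\omega)=\chi(\pi,\omega)~.
  \]
\end{lemma}
\begin{proof}
  Using eq.~\eqref{eq:holevo} and $\pi P=\pi$,
  \begin{align*}
    \sum_y\pi_y\,\chi\bigl(P(y,\cdot),\omega\bigr)&=\sum_y\pi_yH\bigl((P\omega)_y\bigr)-\sum_x\pi_xH(\omega_x)~,\\
    \chi(\pi,P\omega)&=H(\omega(\pi))-\sum_y\pi_yH\bigl((P\omega)_y\bigr)~.
  \end{align*}
  Add the two equations.
\end{proof}

\section{Estimation}
\label{sec:estimation}

Lemma~\ref{lem:split} shows that if a measurement would reveal little about the target, then smoothing would remove most of the uncertainty about it.
We need not determine which case holds, as a coin flip does well enough.

\subsection{Estimation with a prior}

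Fix an ensemble and integers $N,T\geq1$.
Start from $\pi^0=\pi$ and $\omega^0=\rho$.
For $k=0,\ldots,T-1$, let $P$ be the kernel of the reversible measurement for $\pi^k$, and flip a fair coin to choose one of the following.
\begin{itemize}
\item \emph{Measure.} Apply the reversible measurement for $\pi^k$ to $N$ fresh copies. On outcome $y$, set $\pi^{k+1}=P(y,\cdot)$ and $\omega^{k+1}=\omega^k$.
\item \emph{Smooth.} Set $\pi^{k+1}=\pi^k$ and $\omega^{k+1}=P\omega^k$.
\end{itemize}
Finally, output $\hat\rho=\omega^T(\pi^T)$.
The kernels have positive entries, so every $\pi^k$ has full support and the procedure is well defined.
It uses at most $TN$ copies, and does not refer to any observables.

\begin{theorem}
  \label{thm:prior}
  For every ensemble and all $N,T\geq1$, the error of this estimator can be written $\rho_X-\hat\rho=G+W$, for random Hermitian matrices $G$ and $W$ such that
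  \begin{align}
    \E\exp\inprod{A}{G}&\leq\exp\bigl(2T\|A\|^2/N\bigr)\quad\text{for all }A\in\Herm(\X)~,\label{eq:G}\\
    \E\|W\|_1^2&\leq2^{1-T}\chi(\pi,\rho)\leq2^{1-T}\log d~.\label{eq:W}
  \end{align}
  The expectations are over $X\sim\pi$, the coins, and the measurement outcomes.
\end{theorem}
\begin{proof}
  Let $h_k$ denote the coins and outcomes of the first $k$ rounds; it determines $\pi^k$ and $\omega^k$.
  The coins are independent of $X$, and each measurement acts on fresh copies.
  By eq.~\eqref{eq:posterior} and induction, $\pi^k$ is therefore the conditional distribution of $X$ given $h_k$.
  If the next round is a measurement, its outcome also has conditional distribution $\pi^k$.
  Define
  \[
    G=\rho_X-\omega^T_X,\qquad W=\omega^T_X-\hat\rho~.
  \]

  Fix $A$ and let $M_k=M_A(\pi^k,\omega^k)$, so that $M_0=1$.
  Since $M_A$ is linear in its first argument and $\sum_y\pi^k_yP(y,\cdot)=\pi^k$, a measurement round preserves $M_k$ in conditional expectation.
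  A smoothing round multiplies it by at most $e^{2\|A\|^2/N}$, by Proposition~\ref{prop:smoothing} applied to the prior $\pi^k$.
  Hence $\E[M_{k+1}\mid h_k]\leq e^{2\|A\|^2/N}M_k$, and
  \[
    \E\exp\inprod{A}{G}=\E M_T\leq e^{2T\|A\|^2/N}~.
  \]

  Next let $\chi_k=\chi(\pi^k,\omega^k)$.
  By Lemma~\ref{lem:split},
  \[
    \E[\chi_{k+1}\mid h_k]=\frac12\sum_y\pi_y^k\,\chi\bigl(P(y,\cdot),\omega^k\bigr)+\frac12\,\chi(\pi^k,P\omega^k)=\frac{\chi_k}{2}~.
  \]
  Pinsker's inequality and eq.~\eqref{eq:holevo} now give
  \[
    \E\|W\|_1^2\leq2\E D\bigl(\omega^T_X\,\|\,\omega^T(\pi^T)\bigr)=2\E\chi_T=2^{1-T}\chi(\pi,\rho)~.\qedhere
  \]
\end{proof}

\subsection{Removing the prior}

For a nonempty set $\A\subseteq\Herm(\X)$ of matrices of operator norm at most $1$, define the seminorm
\[
  \|B\|_\A=\sup_{A\in\A}|\inprod{A}{B}|\leq\|B\|_1~.
\]
The following minimax argument is as in~\cite{hw,jhl,gpstw}; we include a proof in \S~\ref{sec:omitted}.

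\begin{lemma}
  \label{lem:minimax}
  Let $\PP\subseteq\Dens(\X)$ be convex and contain a positive definite state.
  Suppose that for every ensemble of states in $\PP$, some $n$-copy estimator has $\E\|\rho_X-\hat\rho\|_\A\leq\alpha$.
  Then for every $\eta>0$, there is an $n$-copy estimator with $\E\|\rho-\hat\rho\|_\A\leq\alpha+\eta$ for all $\rho\in\PP$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\A=\{A_1,\ldots,A_m\}$ and $N=\lceil32T\eps^{-2}\log(2m)\rceil$.
  Given any ensemble, apply Theorem~\ref{thm:prior}.
  For $\lambda>0$, Jensen's inequality and eq.~\eqref{eq:G} give
  \[
    \lambda\E\|G\|_\A\leq\log\sum_{i=1}^m\E\bigl[e^{\lambda\inprod{A_i}{G}}+e^{-\lambda\inprod{A_i}{G}}\bigr]\leq\log(2m)+\frac{2T\lambda^2}{N}~.
  \]
  Optimizing over $\lambda$ yields $\E\|G\|_\A\leq\sqrt{8T\log(2m)/N}\leq\eps/2$.
  By eq.~\eqref{eq:W} and the choice of $T$,
  \[
    \E\|W\|_\A\leq\E\|W\|_1\leq\sqrt{2^{1-T}\log d}\leq\eps/4~.
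  \]
  Thus $\E\|\rho_X-\hat\rho\|_\A\leq3\eps/4$.
  The result follows from Lemma~\ref{lem:minimax} with $\PP=\Dens(\X)$ and $\eta=\eps/4$.
\end{proof}

\subsection{Infinite classes}

Because eq.~\eqref{eq:G} holds for every Hermitian matrix, it applies to differences of observables, and so supports chaining.
Let $\cov(\A,u)$ be the least number of operator-norm balls of radius $u$ which cover $\A$, and let
\[
  J(\A)=\int_0^1\sqrt{\log\bigl(2\,\cov(\A,u)\bigr)}\,du~.
\]
Moreover, the dimension enters Theorem~\ref{thm:prior} only through the range of the entropy.

\begin{theorem}
  \label{thm:chaining}
  Let $\PP\subseteq\Dens(\X)$ be convex and contain a positive definite state, and suppose $\sup_\PP H-\inf_\PP H\leq\log d'$ for some $d'\geq2$.
  Let $\A$ be a nonempty set of Hermitian matrices of operator norm at most $1$, and let $\eps\in(0,1]$.
  There is an estimator on $O\bigl(\eps^{-2}\,T(d',\eps)^2J(\A)^2\bigr)$ copies with $\E\|\rho-\hat\rho\|_\A\leq\eps$ for all $\rho\in\PP$.
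\end{theorem}
\begin{proof}
  Every ensemble in $\PP$ has Holevo information at most $\log d'$, as its mean also lies in $\PP$.
  Applying Theorem~\ref{thm:prior} with $T=T(d',\eps)$ therefore gives $\E\|W\|_\A\leq\eps/4$.
  By eq.~\eqref{eq:G}, the process $A\mapsto\inprod{A}{G}$ is centered, and its increment between $A$ and $A'$ is subgaussian with variance proxy $(4T/N)\|A-A'\|^2$.
  Dudley's inequality~\cite[Theorem 8.1.3]{vershynin} bounds the expected supremum of such a process by a universal constant times $\sqrt{T/N}\int_0^\infty\sqrt{\log\cov(\cdot\,,u)}\,du$.
  We apply it to $\A\cup(-\A)$, whose covering number is at most $2\,\cov(\A,u)$, and equals $1$ for $u\geq1$.
  This gives $\E\|G\|_\A\leq C\sqrt{T/N}\,J(\A)$ for a universal $C$.
  Take $N=\lceil4C^2\eps^{-2}\,TJ(\A)^2\rceil$ and apply Lemma~\ref{lem:minimax} with $\eta=\eps/4$.
\end{proof}

\begin{example}[All small circuits]
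  Let $\A$ consist of the acceptance operators of all circuits with $g\geq q$ arbitrary two-qubit gates on $q$ qubits.
  Approximating each gate to within $u/(2g)$ shows that $\cov(\A,u)\leq\bigl(q^2(Cg/u)^{32}\bigr)^g$ for a constant $C$, so $J(\A)^2=O(g\log g)$.
  Hence $O(\eps^{-2}g\log g\,\log^2(q/\eps))$ copies suffice to estimate all of their acceptance probabilities at once.
\end{example}

\section{Applications to Elicitation and Learning}
\label{sec:applications}

\subsection{Wagering mechanisms and prediction markets}

Accuracy alone leaves a small bias, which agents could exploit.
An occasional audit removes it.

\begin{theorem}
  \label{thm:joint}
  For every bounded quantum score $S$ on $\C^d$, every $m$, and all $\eps,\delta\in(0,1)$, there is a joint score on
  $O\bigl(\eps^{-2}\,T(d,\eps)^2\log(2m)\log(2/\delta)\bigr)$
  copies which implements $S$ and is $(\eps,\delta)$-accurate.
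\end{theorem}
\begin{proof}
  Apply Corollary~\ref{cor:shadow} to $A_i=Z_S(r_i)$ with failure probability $\delta/2$, and set $\hat s_i=e_i$.
  Independently, with probability $\delta/2$, choose a uniformly random agent $j$, measure one more copy with $\mu(r_j)$ to obtain $y$, and add $(2m/\delta)(s(r_j,y)-e_j)$ to $\hat s_j$.
  Accuracy follows from a union bound.
  Agent $i$ is audited with probability $\delta/(2m)$, so $\E\hat s_i=\E e_i+(S(r_i;\rho)-\E e_i)=S(r_i;\rho)$.
\end{proof}

An audit can produce a score as large as $1+4m/\delta$.
By Example~\ref{ex:anticommuting}, some scores polynomial in $m$ are in general necessary for exact implementation with this few copies.

Now let $S$ be bounded and (strictly) truthful.
The weighted-score wagering mechanism~\cite{lambert} with $m\geq2$ unit wagers pays agent $i$ the amount $\hat s_i-\frac1{m-1}\sum_{j\neq i}\hat s_j$.
These payments always sum to zero, and have expectation
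\[
  S(r_i;\rho)-\frac1{m-1}\sum_{j\neq i}S(r_j;\rho)~,
\]
which is the payoff proposed in~\cite{frongillo}.
The mechanism is therefore (strictly) truthful, although its measurement depends on all the reports.
With probability at least $1-\delta$, every payment is within $2\eps$ of its expectation.

Similarly, consider a scoring rule market~\cite{hanson} whose state passes through $r_0,r_1,\ldots,r_m$.
When it closes, apply the joint score to these $m+1$ reports, and pay $\hat s_i-\hat s_{i-1}$ for the $i$th trade.
The expected payment is $S(r_i;\rho)-S(r_{i-1};\rho)$ whatever trades come later, and again all payments are within $2\eps$ of their expectations with probability at least $1-\delta$.

\subsection{Machine learning}

Theorem~\ref{thm:chaining} also bounds the sample complexity of learning with a bounded quantum score.
Take $\A=\{Z_S(r)\mid r\in\R\}$, which we assume to be compact, and output a maximizer $\hat r$ of $S(\cdot\,;\hat\rho)$.
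Then
\[
  \max_{r\in\R}S(r;\rho)-\E S(\hat r;\rho)\leq2\E\|\rho-\hat\rho\|_\A\leq2\eps~.
\]
The number of copies is the classical entropy-integral bound, multiplied by $O(T(d,\eps)^2)$.

The same holds with features, as in the model of Fanizza, Quek, and Rosati~\cite{fqr}, provided that the feature distribution is known.
Let $p$ be that distribution, of full support on a finite set.
Each example is a feature $f\sim p$ together with one copy of an unknown state $\rho^{(f)}\in\Dens(\C^d)$, that is, one copy of $\bigoplus_fp_f\rho^{(f)}$.
States of this form make up a convex set on which the entropy lies in $[H(p),H(p)+\log d]$.
A hypothesis $h$ mapping features to reports corresponds to the observable $\bigoplus_fZ_S(h(f))$.
Thus $O(\eps^{-2}\,T(d,\eps)^2\log(2m))$ examples suffice to compete with the best of $m$ hypotheses, however many features there are.

\section{Discussion and Future Directions}
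\label{sec:discussion}

\subsection{The remaining factor}

Whether $O(\eps^{-2}\log m)$ copies always suffice remains open.
Our argument loses one factor of $T$ because each measurement round needs fresh copies, and another because the variance proxies of the smoothing rounds add up.
Theorem~\ref{thm:main} also restricts any counterexample.
For constant $\eps$, an overhead of $(\log m)^{c}$ would require states on at least $\exp(\Omega((\log m)^{c/2}))$ qubits.
We would also like to know whether the dependence on $\log(1/\delta)$ can be made additive, as it is classically.

\subsection{Explicit measurements}

Given a prior, our estimator is explicit.
The worst-case estimator comes from the minimax theorem, and we do not know an efficient implementation of either.
The observables must also be fixed before the measurement in the worst case.
Some such restriction is needed, since for adaptively chosen observables, a bound polylogarithmic in $m$ must depend polynomially on $\log d$; see the discussion in~\cite{copw,gpstw}.

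\subsection{Unbounded scores and projective measurements}

Theorem~\ref{thm:joint} uses several copies, general measurements, and bounded scores.
After rescaling, it covers the log spectral score when the eigenvalues of the reports are bounded below.
It does not address the unrestricted log score, or the question in~\cite{frongillo} of settling a mechanism by a projective measurement on one copy.
For the log score, it would be useful to have a version of Theorem~\ref{thm:prior} in which $\|A\|^2$ is replaced by the variance of $A$ in the true state.

\appendix

\section{Omitted Proofs}
\label{sec:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:minimax}]
  Let $\Y\subseteq\Dens(\X)$ be a finite set such that every state is within $\eta$ of $\Y$ in trace norm.
  The set $\mathcal M=\Meas_\Y(\X^{\otimes n})$ is compact and convex.
  For $\mu\in\mathcal M$, define
  \[
    \ell(\mu,\rho)=\sum_{\tau\in\Y}\inprod{\mu_\tau}{\rho^{\otimes n}}\,\|\rho-\tau\|_\A~,
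  \]
  which is continuous in both arguments and affine in $\mu$.

  Let $(\rho_x)_{x\in\Theta}$ be finitely many positive definite states in $\PP$.
  Each $\pi\in\Delta_\Theta$ defines an ensemble on its support.
  Rounding the output of the estimator for that ensemble to a nearest point of $\Y$ gives some $\mu\in\mathcal M$ with $\sum_x\pi_x\ell(\mu,\rho_x)\leq\alpha+\eta$.
  This sum is continuous and affine in each of $\pi$ and $\mu$, both of which range over compact convex sets.
  The minimax theorem~\cite{sion} therefore gives
  \[
    \min_{\mu\in\mathcal M}\max_{x\in\Theta}\ell(\mu,\rho_x)
    =\max_{\pi\in\Delta_\Theta}\min_{\mu\in\mathcal M}\sum_x\pi_x\ell(\mu,\rho_x)\leq\alpha+\eta~.
  \]

  Thus the closed sets $\{\mu\in\mathcal M\mid\ell(\mu,\rho)\leq\alpha+\eta\}$, indexed by the positive definite $\rho\in\PP$, have the finite intersection property.
  By compactness, some $\mu$ belongs to all of them.
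  As $\PP$ is convex and contains a positive definite state, such states are dense in $\PP$.
  By continuity, $\ell(\mu,\rho)\leq\alpha+\eta$ for all $\rho\in\PP$.
\end{proof}

\end{document}
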